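\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{examp}{Example}
\newtheorem{rk}{Remark}

\newcommand\bib[1]{\bibitem[#1]{#1}}
\newcommand\op[1]{\mathop{\rm #1}\nolimits}
\newcommand\g{\mathfrak{g}}
\newcommand\m{\mathfrak{m}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Pol{\mathrm{Pol}}
\newcommand\ve{\varepsilon}
\newcommand\vp{\varphi}

\begin{document}

\title[Quasiconformal maps and filtered Lie equations]
{Quasiconformal equivalence of distributions\\ via filtered Lie equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the local bi-Lipschitz, quasiconformal and smooth equivalence
problems coincide for vector distributions with finite-dimensional Tanaka
algebras. In infinite type this fails.
\end{abstract}

\maketitle

\section{Introduction and the main result}\label{S1}

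Let $\Delta\subset TM$ be a smooth bracket generating distribution. A metric on
$\Delta$ turns $M$ into a Carnot--Carath\'eodory space, whose local bi-Lipschitz
class depends on $\Delta$ alone. A basic problem of the metric theory (see
\cite{G}) is how much of $\Delta$ can be recovered from this class.

By \cite{P,MM} the symbol of $\Delta$, a graded nilpotent Lie algebra $\m_x$,
can be recovered. It is even invariant under \emph{quasiconformal} maps, by
which we mean locally quasisymmetric homeomorphisms. However, distributions with
the same symbol can have functional moduli, already in dimension five \cite{Ca}.
We show that the metric detects all these moduli when $\Delta$ has \emph{finite
type}, that is, when the Tanaka prolongation $\g(x)$ of $\m_x$ is
finite-dimensional.

\begin{theorem}\label{thm1}
Let $(M,\Delta)$ and $(M',\Delta')$ be sub-Riemannian manifolds, and let
$\Delta$ have finite type on a dense set. Then every quasiconformal
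homeomorphism $f:M\to M'$ is, on an open dense subset of $M$, a $C^\infty$
diffeomorphism taking $\Delta$ to $\Delta'$.

In particular, $M$ and $M'$ have quasiconformally (or bi-Lipschitz) equivalent
non-empty open subsets if and only if they have such subsets on which $\Delta$
and $\Delta'$ are diffeomorphic.
\end{theorem}

The symbol may vary with the point, and no analyticity is assumed. By
\cite{DR,OW}, finite type means that $\op{rank}\op{ad}_y\ge2$ for all non-zero
$y\in\g_{-1}\otimes\C$. This holds for the growth vectors $(2,3,5,\dots)$ and
$(m,\frac{m(m+1)}2,\dots)$, $m\ge3$, and for quaternionic contact structures.
In Section \ref{S5} we prove that $f$ is smooth everywhere if the distributions
carry a natural conformal structure (Theorem \ref{thm2}), and that both
assertions of Theorem \ref{thm1} fail in infinite type (Theorem \ref{thm3}).

The closest earlier result is due to Le Donne, Ottazzi and Warhurst \cite{LOW}.
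They found a sub-Riemannian nilpotent group that is not locally quasiconformal
to its tangent cone; their method needs a symbol whose only graded automorphisms
are the dilations. On Carnot groups of finite type, contact diffeomorphisms of
class $C^2$ \cite{OW} or $C^1$ \cite{L} are smooth, and Kleiner, M\"uller and
Xie \cite{KMX} conjecture the same for quasiconformal maps. We do not settle
that conjecture. Our concern is the equivalence of curved distributions, for
which one open set of smoothness is enough.

The main tool is Kruglikov's observation \cite{K} that, in weighted jets, the
symbol of the Lie equation is bounded by the Tanaka algebra. We convert it into
an estimate for rough approximate symmetries, and apply the estimate where the
distortion of $f$ is almost maximal. Points of almost maximal derivative were
used by Preiss \cite{Pr} to obtain differentiability. The iteration over scales
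follows the pattern of \cite{Cm,R}.

\section{Tanaka algebra and blow-ups of a quasiconformal map}\label{S2}

The derived flag $\Delta=\Delta_1\subset\dots\subset\Delta_\nu=TM$ has locally
constant ranks on an open dense set. We work locally on this set, so all
distributions below are equiregular. The symbol is
$\m_x=\g_{-\nu}\oplus\dots\oplus\g_{-1}$, where $\g_{-k}=\Delta_k/\Delta_{k-1}$
at $x$, and $\g(x)=\oplus\g_k(x)$ is its Tanaka prolongation \cite{T}.

Choose a frame $X_1,\dots,X_n$ with weights $w_1\le\dots\le w_n$, such that the
fields of weight at most $k$ span $\Delta_k$ and $X_1,\dots,X_m$ is an
orthonormal frame of $\Delta$. Let $\op{vol}$ be the volume defined by the
frame, $d$ the distance, and $Q=\sum w_i$. Through the exponential map, the
frame identifies the Carnot group $G_p$ of $\m_p$ with $\R^n$. The product is
written $\xi\cdot\eta$, and the dilations are $\delta_t\xi=(t^{w_i}\xi_i)$. Put
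$B=(-1,1)^n$, $B_t=\delta_tB$ and
 $$
\Phi_{p,t}(\xi)=\exp\Bigl(\sum t^{w_i}\xi_iX_i\Bigr)(p),\qquad
U(p,t)=\Phi_{p,t}(B).
 $$
The following facts are standard \cite{NSW,Be,J}. They hold locally uniformly in
$p$, for bounded $\xi,\eta$ and small $t$.

\smallskip
(a) The fields $X_i^{p,t}=t^{w_i}\Phi_{p,t}^*X_i$ are smooth in $(p,t,\xi)$ up
to $t=0$, and their Taylor coefficients in $t$ are polynomial in $\xi$. The
fields $X_i^{p,0}$ form the left-invariant frame of $G_p$. Hence
$\Phi_{p,t}^*\op{vol}=t^Q(1+O(t))\,d\xi$.

(b) The set $U(p,t)$ lies between the balls of radii $t/C$ and $Ct$ about $p$.
The $L^2$ Poincar\'e inequality for the horizontal gradient holds on balls.

(c) If $q=\Phi_{p,t}(\eta)$, then
$\Phi_{p,t}^{-1}\Phi_{q,\rho t}(\xi)=T(\eta,\delta_\rho\xi)$, where
$T(\eta,\xi)=\exp(\sum\xi_iX_i^{p,t})(\eta)$. By (a),
$T(\eta,\xi)=\eta\cdot\xi+O(t)$ with all derivatives.

\smallskip
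The corresponding objects on $M'$ are denoted by $Y_i$, $\Psi_{y,t}$, $\m'_y$,
$G'_y$, $d'$.

We use the following properties of a quasiconformal map $f:M\to M'$; see
\cite{MM,HK,HKST,Ty} and the account in \cite{CCLO}. The number $Q$ is the same
for $M$ and $M'$. The maps $f^{\pm1}$ preserve null sets, so the change of
variables formula holds with a Jacobian $J>0$. There is a matrix function
$A\in L^Q_{loc}$ such that, in the weak sense,
 $$
X_if=\sum_{k\le m}A_i^k\,Y_k\circ f,\qquad i\le m.
 $$
For almost every $x$ the matrix $A(x)$ extends to a graded isomorphism
$\hat A(x):\m_x\to\m'_{f(x)}$, and $J(x)=|\det\hat A(x)|$. The ratio $|A|^Q/J$
is locally bounded. Here $|\cdot|$ is the Euclidean norm.

Given $\lambda>0$, we write $\bar t=(1+\lambda)t$ and define the \emph{blow-up}
 $$
F=F_{p,t}=\Psi_{f(p),\lambda t}^{-1}\circ f\circ\Phi_{p,t}.
 $$
Thus $F(0)=0$ and $F_{p,\theta t}=\delta_\theta^{-1}F_{p,t}\delta_\theta$.
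Functions on $M$ are transferred to $\R^n$ by $\Phi_{p,t}$ without change of
notation. Then
 \begin{equation}\label{e1}
X_i^{p,t}F=\sum_{k\le m}\lambda^{-1}A_i^k\;Y_k^{f(p),\lambda t}\circ F,
\qquad i\le m.
 \end{equation}
If $q=\Phi_{p,t}(\eta)$ and $T'$ is the map of (c) for $M'$, then
 \begin{equation}\label{e2}
F_{p,t}\bigl(T(\eta,\delta_\rho\xi)\bigr)
=T'\bigl(F_{p,t}(\eta),\,\delta_\rho F_{q,\rho t}(\xi)\bigr).
 \end{equation}

\section{Weighted jets and the Lie equation}\label{S3}

Identify a map $u:G_p\to\m_p$ with the vector field $\sum u_kX_k^{p,0}$. This
field preserves the horizontal distribution if and only if it solves the Lie
equation $\Box_pu=0$, where
 $$
\Box_pu=\bigl(X_i^{p,0}u+[e_i,u]\ \bmod\ \g_{-1}\bigr)_{i\le m}
 $$
and $e_1,\dots,e_m$ is the basis of $\g_{-1}$. Let $\Pol_d$ be the space of
(vector-valued) polynomials of degree at most $d$. Let $\|\cdot\|_{-N}$ be the
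norm of $H^{-N}(B)=H^N_0(B)^*$; note that $\|g\|_{-n}\le C\|g\|_{L^1}$. As all
norms on $\Pol_d$ are equivalent,
 \begin{equation}\label{e3}
\|g\|_{L^s(B)}\le C_{d,N}\bigl(\op{dist}_{L^s(B)}(g,\Pol_d)+\|g\|_{-N}\bigr),
\qquad s=2,\infty.
 \end{equation}

\begin{prop}\label{prop1}
Let $\Delta$ have finite type at $x_0$. There is $N$, and for every $d_0$ there
are $d$ and $C$, such that
 $$
\inf_{\Pi\in\Pol_d}\|u-\Pi\|_{-N}\le C\,\|\Box_pu-\pi\|_{-n}
 $$
for all $p$ near $x_0$, all $u\in L^2(B)$ and all $\pi\in\Pol_{d_0}$.
\end{prop}

\begin{proof}
The first step is the duality of \cite[\S4]{K}. Left-invariant scalar
differential operators on $u$ form a graded module over the enveloping algebra
$U(\m_p)$. It has the basis $X^Iu_l$, where $X^I$ is an ordered monomial in the
$X_i^{p,0}$ of weight $w(I)$. We give $X^Iu_l$ the weight $w(I)-w_l$. Evaluation
at $0$ makes the part of weight $k$ dual to the space of polynomial vector
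fields of weight $k$. The annihilator of the submodule generated by $\Box_p$
consists of the symmetries of weight $k$, and these embed into $\g_k(p)$ by
\cite[Theorem 1]{K}. So there is $\kappa$ such that at $p=x_0$ the submodule
contains all operators of weight $k\ge\kappa$. For each $k$ this is the
surjectivity of a matrix depending continuously on $p$. Hence it persists near
$x_0$, with a bounded right inverse.

By homogeneity, a partial derivative $\partial^\sigma$ is a combination, with
polynomial coefficients, of operators $X^I$ with $w(I)\ge|\sigma|$. Therefore
 $$
\partial^\sigma u=R_\sigma\Box_pu\qquad\text{for }|\sigma|=\kappa+\nu,
 $$
where the $R_\sigma$ are differential operators of some order $r$ with bounded
polynomial coefficients. Put $N=n+r$. Differentiating until the polynomials
$R_\sigma\pi$ disappear, we get
$\|\nabla^{d+1}u\|_{-N-d-1}\le C\|\Box_pu-\pi\|_{-n}$ for some $d$. It remains
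to apply $d+1$ times the Ne\v cas inequality \cite{N}, which says that
$\inf_{c\in\R}\|g-c\|_{-k}\le C\|\nabla g\|_{-k-1}$.
\end{proof}

\begin{prop}\label{prop2}
Let $\Delta$ have finite type at $x_0$. If $A$ is H\"older continuous on an open
set sufficiently close to $x_0$, then on this set $f$ is a $C^\infty$
diffeomorphism taking $\Delta$ to $\Delta'$.
\end{prop}

\begin{proof}
Let $\alpha\le1$ be the H\"older exponent, and take $\lambda=1$. By continuity
the isomorphism $\hat A=\hat A(p)$ exists at every point $p$, provided that
$A(p)\ne0$. This proviso holds wherever we apply the proposition, and we include
it among the hypotheses. The map $f$ is Lipschitz, so $F$ is bounded on bounded
sets, and (\ref{e1}) gives
 $$
X_i^{p,t}(F-\hat A)=\sum_kA_i^k(p)
\bigl(Y_k^{f(p),0}\circ F-Y_k^{f(p),0}\circ\hat A\bigr)+O(t^\alpha).
 $$
The $l$-th component of $Y_k^{f(p),0}$ depends only on coordinates of weight
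less than $w_l$. Integrating along horizontal curves and using induction on the
weight, we obtain, uniformly on $B$,
 \begin{equation}\label{e4}
F=\hat A+O(t^\alpha),\qquad X_i^{p,t}F=X_i^{p,0}\hat A+O(t^\alpha)\quad(i\le m).
 \end{equation}

Let $S(\mu)$ be the statement that
$\op{dist}_{L^\infty(B)}(F_{p,t},\Pol_d)=O(t^\mu)$ for some $d$, locally
uniformly in $p$. Thus $S(\alpha)$ holds. Assume $S(\mu)$ with $\mu\ge\alpha$,
and write $F=P+u$ with $P\in\Pol_d$ and $u=O(t^\mu)$. Then
$P=\hat A+O(t^\alpha)$ with all derivatives. Let $\omega$ be the coframe dual to
$Y^{f(p),\lambda t}$, let $\omega_F$ be its value at $F$, and let
$X=X_i^{p,t}$, $i\le m$. Equation (\ref{e1}) says that, modulo $\g'_{-1}$,
 $$
0=\omega_F(XF)=\omega_P(XP)+\omega_P(Xu)+(\omega_F-\omega_P)(XF).
 $$
By (a) the first term on the right is a polynomial of bounded degree, up to
$O(t^{\mu+1})$. By (\ref{e4}) the other two add up to the linearization at
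$\hat A$ of the equation with $t=0$, applied to $u$, with an error
$O(t^{\mu+\alpha})$ in $H^{-1}$. This linearization is $\hat A\,\Box_p(Zu)$,
where $Z=\hat A^{-1}\omega_{\hat A}|_{t=0}$ is a polynomial matrix with
polynomial inverse. Proposition \ref{prop1} now gives a polynomial $\Pi$, of
bounded degree and size, with $\|F-\Pi\|_{-N}=O(t^{\mu+\alpha})$.

Put $N'=\nu N+Q$ and $\rho=t^{\alpha/2N'}$. For $\eta\in B_{1/2}$ let
$g(\xi)=(F-\Pi)(T(\eta,\delta_\rho\xi))$. Then
 $$
\|g\|_{-N}\le C\rho^{-N'}t^{\mu+\alpha}=Ct^{\mu+\alpha/2}.
 $$
Apply (\ref{e2}) and $S(\mu)$ at the scale $\rho t$, and replace $T,T'$ by their
Taylor polynomials of high order in the second argument. This shows that $g$ is
uniformly within $O((\rho t)^\mu)$ of a polynomial of bounded degree. By
(\ref{e3}), $(F-\Pi)(\eta)=g(0)=O(t^{\mu+\alpha'})$ with
$\alpha'=\alpha^2/2N'$. Passing from $t$ to $t/2$, we get $S(\mu+\alpha')$.

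Since $N$ does not depend on $\mu$, the statement $S(\mu)$ holds for all $\mu$.
In fixed charts the $k$-th derivatives of $\Psi_{f(p),t}P\Phi_{p,t}^{-1}$ are
$O(t^{-\nu k})$. Hence on Euclidean balls of radius $\varrho=t^{2\nu}$ the map
$f$ is approximated by polynomials of bounded degree, up to any prescribed power
of $\varrho$. By Campanato's characterization of H\"older spaces \cite{Cm}, $f$
is smooth. Its differential preserves the flags and induces the isomorphism
$\hat A$, so it is invertible.
\end{proof}

\section{Maps of almost extremal distortion}\label{S4}

Fix a point $x_0$ of finite type and an $m\times m$ matrix $E$ that extends to a
graded isomorphism $\hat E:\m_{x_0}\to\m'_{f(x_0)}$. Fix also numbers $K,c>0$
and a linear form $\ell$ on matrices. For $\lambda>0$ put
 $$
v=A/\lambda-E,\qquad j=J/\lambda^Q,\qquad h=Kj-1-\ell(v).
 $$
We study $f$ under the one-sided condition
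 \begin{equation}\label{e5}
h\ge c\,|v|^2\quad\text{almost everywhere}.
 \end{equation}
Constants may depend on $f$ and the fixed data. They do not depend on
$\lambda,p,t,\tau$, nor on $\rho$ unless this is indicated.

Let $D(p,t)$ be the mean of $h\circ\Phi_{p,t}$ over $B$. Call a pair $(p,t)$
\emph{$\tau$-small} if (\ref{e5}) holds on $U(p,t)$ and each of $D(p,t)$,
$\bar t$, $d(p,x_0)$, $d'(f(p),f(x_0))$ is at most $\tau$. Let $\mathcal P$ be
the space of polynomial maps whose $k$-th component has weighted degree at most
$w_k$, and put
 $$
\beta(p,t)=\op{dist}_{L^2(B)}(F_{p,t},\mathcal P).
 $$

\begin{prop}\label{prop3}
There are $\theta,\gamma\in(0,\frac12)$ and $C_1,d,N$ with the following
property. If $\rho$ is small enough and $\tau\le\tau(\rho)$, then every
$\tau$-small pair $(p,t)$ satisfies, with $\beta=\beta(p,t)$:

{\rm(i)} $\sup_B|F-\hat E|\to0$, and so $\beta\to0$, uniformly as $\tau\to0$;

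{\rm(ii)} $\displaystyle\beta(p,\theta t)\le\tfrac14\beta+
C_1\rho\,\min\Bigl\{\sqrt\tau,\sup_{q\in U(p,t/2)}\beta(q,\rho t)\Bigr\}
+C_\rho\bar t$;

{\rm(iii)} the distance from $h\circ\Phi_{p,t}$ to $\Pol_d$ in $H^{-N}(B_{1/2})$
is at most
 $$
C\bigl(\beta^2+\beta\sqrt\tau+\tau\beta^\gamma+\bar t\,\bigr).
 $$
\end{prop}

\begin{proof}
(i) By (\ref{e5}) we have $\|v\|_{L^2}\le C\sqrt\tau$, and so $\int_Bj\le C$. By
quasisymmetry $f(U(p,t))$ contains a ball of radius comparable to its diameter.
Hence this diameter is $O(\lambda t)$. Quasisymmetry then bounds $F$ in a
H\"older space on $\bar B$. By (\ref{e1}), a limit of such maps as $\tau\to0$
fixes $0$ and solves $X_i^{x_0,0}F=\sum E_i^kY_k^{f(x_0),0}\circ F$. So it
equals $\hat E$.

\smallskip
\emph{Linearization.} Let $P\in\mathcal P$ be the orthogonal projection of $F$;
by (i) it is close to $\hat E$. Define $u$ by $F=P\cdot u$, the pointwise
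product in $G'_{f(p)}$. Then $|u|\asymp|F-P|$. With the H\"older bound this
gives
 $$
\|u\|_{L^2}\le C\beta,\qquad\|u\|_{L^\infty}\le C\beta^\gamma
 $$
for some $\gamma>0$. Let $\omega$ be the left Maurer--Cartan form of
$G'_{f(p)}$, and write $X_i$ for $X_i^{p,t}$, $i\le m$. Then
 $$
\omega(X_iF)=e^{-\op{ad}u}\,\omega(X_iP)+\frac{1-e^{-\op{ad}u}}{\op{ad}u}\,X_iu .
 $$
Regard the columns $E_i,v_i$ as elements of $\g'_{-1}$. By (\ref{e1}) and (a),
$\omega(X_iF)=E_i+v_i+O(\bar t(1+|v|))$ and
$\omega(X_iP)=E_i+\pi_i+O(\bar t)$, where $\pi_i\in\Pol_\nu$. Therefore
 \begin{equation}\label{e6}
\begin{gathered}
X_iu+[E_i,u]=v_i-\pi_i+\mathcal R_i,\\
|\mathcal R|\le C|u|\bigl(|u|+|v|+|\pi|\bigr)+C\bar t\,(1+|v|).
\end{gathered}
 \end{equation}
Take the norm $\|\cdot\|_{-n}$ in (\ref{e6}) and absorb the term $|u||\pi|$.
This gives $\|\pi\|_{L^\infty}\le C(\beta+\sqrt\tau)$. Consequently, with
$\epsilon=\beta^2+\beta\sqrt\tau+\bar t$,
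 \begin{equation}\label{e7}
\|X_iu\|_{L^2}\le C(\beta+\sqrt\tau),\qquad\|\mathcal R\|_{L^1}\le C\epsilon.
 \end{equation}
In (\ref{e6}) replace $X_i$ by $X_i^{x_0,0}$ and the bracket by that of
$\m'_{f(x_0)}$. The error is $O(\tau\beta)$ in $H^{-1}$. Modulo $\g'_{-1}$ the
term $v_i$ disappears, and the left side becomes
$\hat E\,\Box_{x_0}\hat E^{-1}u$. By Proposition \ref{prop1} there is a
polynomial $\Pi$ of bounded degree with
 \begin{equation}\label{e8}
\|u-\Pi\|_{-N}\le C\epsilon,\qquad\|\Pi\|_{L^\infty}\le C(\beta+\bar t).
 \end{equation}

(ii) Cover $U(p,t/2)$ by $O(\rho^{-Q})$ sets $U(q_l,\rho t)$ with
$q_l=\Phi_{p,t}(\eta_l)$, $\eta_l\in B_{1/2}$, such that the circumscribed balls
have bounded overlap and lie in $U(p,t)$. Each pair $(q_l,\rho t)$ is
$C_\rho\tau$-small, so (i) applies to it. Put
$T_l(\xi)=T(\eta_l,\delta_\rho\xi)$. Let $o_l$ be the $L^2(B)$-distance from
$u\circ T_l$ to $\Pol_{d'}$, where $d'$ is large and fixed.

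By (c) the maps $T,T'$ are polynomial up to $O(\bar t)$, and $\delta_\rho$
contracts by the factor $\rho$. So (\ref{e2}) gives
$o_l\le C\rho\,\beta(q_l,\rho t)+C\bar t$. On the other hand, the Poincar\'e
inequality and (\ref{e7}) give
$\sum\rho^Qo_l^2\le C\rho^2(\beta+\sqrt\tau)^2$. By (\ref{e3}) and (\ref{e8}),
 $$
\|(u-\Pi)\circ T_l\|_{L^2(B)}\le Co_l+C_\rho\epsilon .
 $$
The Jacobian of $T_l$ is comparable to $\rho^Q$. Summing over $l$, we get
 \begin{equation}\label{e9}
\|u-\Pi\|_{L^2(B_{1/2})}\le
C\rho\,\min\bigl\{\beta+\sqrt\tau,\ \max_l\beta(q_l,\rho t)\bigr\}+C_\rho\epsilon .
 \end{equation}
The polynomial $P\cdot\Pi-P$ has bounded degree and size $O(\beta+\bar t)$. After
conjugation by $\delta_\theta$, its monomials that do not belong to $\mathcal P$
acquire a factor at most $\theta$. Hence
 $$
\beta(p,\theta t)\le C\theta(\beta+\bar t)+C_\theta\|u-\Pi\|_{L^2(B_{1/2})}.
 $$
Fix $\theta$ with $C\theta\le\frac18$. Then (\ref{e9}) and (i) imply (ii), if
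first $\rho$ and then $\tau$ are small.

\smallskip
(iii) We increase $d$ and $N$ when necessary. The $\g'_{-1}$-component of
(\ref{e6}), together with (\ref{e7}) and (\ref{e8}), shows that $v$ is within
$C\epsilon$ of $\Pol_d$ in $H^{-N}$. It remains to treat $j$.

The map $P$ is block triangular with invertible constant diagonal blocks. So it
has a polynomial inverse $P^{-1}$ and a constant Jacobian $j_0$. We have
 $$
P^{-1}(F(\xi))=\xi+Z(\xi)u(\xi)+O(|u|^2)
 $$
with a bounded polynomial matrix $Z$. This map is uniformly close to the
identity, so its image contains $B_{1/2}$. For $\vp\in C_c^\infty(B_{1/2})$ with
$\|\vp\|_{C^2}\le1$, the change of variables formula gives
$\int_B\vp(P^{-1}\circ F)\,j=j_0\int\vp+O(\bar t)$. Since
$|Kj-1|\le h+C|v|$, it follows that
 $$
\int\vp\,j=j_0\!\int\vp-\frac1K\int d\vp(Zu)
+O\Bigl(\bar t+\int|u|\bigl(|u|+|v|+h\bigr)\Bigr).
 $$
The error term is $O(\epsilon+\tau\beta^\gamma)$. Replacing $u$ by $\Pi$ with
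the help of (\ref{e8}), we see that $j$ is within
$C(\epsilon+\tau\beta^\gamma)$ of the polynomial $j_0+K^{-1}\op{div}(Z\Pi)$.
\end{proof}

By (ii), $\beta$ is much smaller than $\sqrt\tau$. By (iii), the averages of $h$
then change by much less than $\tau$ from one scale to the next. We now show
that these changes cannot add up to $\tau$.

\begin{prop}\label{prop4}
For every sufficiently small $\tau>0$ there is $\ve>0$ with the following
property. Suppose that for some $\lambda$ condition {\rm(\ref{e5})} holds on the
ball $O$ with center $p_*$ and radius $R$, that the mean of $h$ over $O$ is at
most $\ve$, and that $d(p_*,x_0)+(1+\lambda)R\le\ve$. Then near $p_*$ we have
$h\le\tau$, and $f$ is a $C^\infty$ diffeomorphism taking $\Delta$ to $\Delta'$.
\end{prop}

\begin{proof}
We choose $\rho$, then $\tau$, then $\ve$; the symbol $o(1)$ refers to
$\ve\to0$. Consider the pairs $(p,t)$ with $d(p,p_*)\le R/2$ and
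$t\le R_1=c_0R$, where $c_0\le\frac1{16}$ is such that $U(p,t)\subset O$. Call a
pair \emph{bad} if $D(p,t)>\tau$. The other pairs are $\tau$-small. Since
$D(p,t)\le C\ve(R/t)^Q$, all bad pairs have $t/R=o(1)$.

Suppose there is a bad pair $(p,r)$ with $d(p,p_*)\le R/8$. If there is a bad
pair $(q,s)$ with $s\ge4r$ and $d(p,q)\le\sqrt{sR}$, replace $(p,r)$ by it, and
repeat. The process stops, and the total displacement is $o(1)R$. So we obtain a
bad pair $(p,r)$ with $d(p,p_*)\le R/4$, such that all pairs in
 $$
\Omega=\{(q,s):\ 4r\le s\le R_1,\ d(p,q)\le\sqrt{sR}\,\}
 $$
are $\tau$-small.

By Proposition \ref{prop3}(i), $\beta(q,s)=o(1)$ for $\theta R_1<s\le R_1$.
Descending in $s$ with $q$ fixed, and using the first bound in (ii), we get
 \begin{equation}\label{e10}
\beta\le2C_1\rho\sqrt\tau\quad\text{on }\Omega .
 \end{equation}
Let $\rho$ be small, in particular $C_1\rho\le\frac14$. Whenever $(q,s/\theta)$
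is $\tau$-small, the second bound in (ii) gives
 \begin{equation}\label{e11}
\beta(q,s)\le\tfrac12\sup\bigl\{\beta(q',s'):\
\rho s\le s'\le s/\rho,\ d(q,q')\le s/\rho\bigr\}+C_\rho\bar s .
 \end{equation}

For $4r\le t\le R_1$ let $k=k(t)\ge0$ be the largest integer such that
$\rho^kt\ge4r$ and $\rho^{-3k}t\le R_1$. Apply (\ref{e11}) $k$ times, starting
from $(p,t)$. The pairs that occur satisfy $\rho^kt\le s\le\rho^{-k}t$ and
$d(p,q)\le2\rho^{-k}t$, so they lie in $\Omega$. By (\ref{e10}),
 $$
\beta(p,t)\le2^{1-k}C_1\rho\sqrt\tau+C_\rho\,\ve\,(t/R)^{2/3}.
 $$
Let $t_i=2^ir$, $2\le i\le I$, be the scales of this form in $[4r,R_1]$. Each
value of $k$ is taken by at most $C\log(1/\rho)$ of them. Hence the bounds $b_i$
that (iii) gives at $(p,t_i)$ satisfy
 $$
\sum b_i\le C\rho\log(1/\rho)\,\tau+C_\rho\tau^{1+\gamma/2}+o(1).
 $$

Let $H_i\in\Pol_d$ be the corresponding approximations of $h\circ\Phi_{p,t_i}$.
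As $\Phi_{p,t_i}=\Phi_{p,t_{i+1}}\circ\delta_{1/2}$, we have
$\sup_B|H_i-H_{i+1}\circ\delta_{1/2}|\le C(b_i+b_{i+1})$. Composition with
$\delta_{1/2}$ does not increase the supremum over $B$, and
$\sup_B|H_I|\le Cb_I+o(1)$. Therefore $\sup_B|H_2|\le C\sum b_i+o(1)$. Now test
the non-negative function $h\circ\Phi_{p,4r}$ against a fixed non-negative
$\vp\in C_c^\infty(B_{1/2})$ equal to $1$ on $B_{1/4}$. This yields
 $$
\tau<D(p,r)\le C\rho\log(1/\rho)\,\tau+C_\rho\tau^{1+\gamma/2}+o(1),
 $$
which is false for a suitable choice of $\rho,\tau,\ve$.

Thus there are no bad pairs with $d(p,p_*)\le R/8$. By Lebesgue differentiation,
$c|v|^2\le h\le\tau$ almost everywhere near $p_*$. In particular, $A$ is bounded
and bounded away from zero there. For $p$ near $p_*$ and small $t$, we can now
iterate (\ref{e11}) as long as $\rho^{-3k}t\le R_1$. Since $\beta$ is bounded,
this gives $\beta(p,t)=O(t^\alpha)$ for some $\alpha\in(0,1)$; from here on the
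constants may depend on $\lambda$ and $R$.

For $i,k\le m$ equation (\ref{e1}) gives $X_i^{p,t}F^k=A_i^k/\lambda+O(t)$,
while $X_i^{p,0}P^k$ is constant for $P\in\mathcal P$. So $A\circ\Phi_{p,t}$ is
within $O(t^\alpha)$ of a constant in $H^{-1}(B)$. Fix $\vp\in C_c^\infty(B)$ of
integral $1$, and let $A_t(p)=\int\vp\;A\circ\Phi_{p,t}$. It follows that
$A_t(p)-A_s(q)=O(t^\alpha)$ for $t/2\le s\le t$ and $d(p,q)\le t$. Since
$A_t\to A$ almost everywhere, $A$ is H\"older continuous near $p_*$. It does not
vanish there, so Proposition \ref{prop2} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm1} and other applications}\label{S5}

\begin{proof}[Proof of Theorem \ref{thm1}]
Finite type is an open condition. Indeed, $\g_k(p)$ is the kernel of $\Box_p$ on
the polynomial fields of weight $k$ \cite{T}, and $\g_k=0$ implies
$\g_{k+1}=0$ for $k\ge0$. So every non-empty open set contains a small ball $W$
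such that Section \ref{S2} applies near $\bar W$ and $\Delta$ has finite type on
$\bar W$. We must find a point of $W$ near which $f$ is a diffeomorphism.

Let $\|\cdot\|$ be a norm on matrices such that $\|a\|^2-c|a|^2$ is convex for
some $c>0$; the Euclidean norm will do. Let $K$ be the essential supremum of
$\|A\|^Q/J$ on $W$. Choose Lebesgue points $p_l\in W$ of $A$ and $J$, at which
$\hat A$ exists and $J=|\det\hat A|$, such that this ratio tends to $K$. Put
$\lambda_l=\|A(p_l)\|$. After passing to a subsequence, $p_l\to x_0\in\bar W$
and $A(p_l)/\lambda_l\to E$ with $\|E\|=1$. The extensions of
$A(p_l)/\lambda_l$ are bounded, because $\g_{-1}$ generates $\m$, and their
determinants tend to $1/K$ in absolute value. So $E$ extends to an isomorphism
$\hat E:\m_{x_0}\to\m'_{f(x_0)}$.

By convexity $\|E+v\|^2\ge1+\ell_0(v)+c|v|^2$ for some linear form $\ell_0$. Put
$\ell=\frac Q2\ell_0$. For every $\lambda$ we have, almost everywhere in $W$,
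 $$
Kj\ge\|E+v\|^Q\ge1+\tfrac Q2\bigl(\|E+v\|^2-1\bigr)\ge1+\ell(v)+c|v|^2 .
 $$
This is (\ref{e5}). For $\lambda=\lambda_l$ the value $h(p_l)$ tends to $0$.
Hence Proposition \ref{prop4} applies with $p_*=p_l$, if $l$ is large and then
$R$ is small.

The last assertion of the theorem follows, since an equivalence of distributions
is locally bi-Lipschitz.
\end{proof}

\begin{examp}\label{ex1}\rm
All $(2,3,5)$ distributions have the same symbol. Such a distribution is locally
diffeomorphic to the flat model exactly when its Cartan quartic vanishes
\cite{Ca}. By Theorem \ref{thm1} and the continuity of the quartic, this is also
the condition for being locally quasiconformal to the tangent cone. For a sphere
rolling on a sphere of a different radius, it holds if and only if the radii are
in the ratio $1:3$ \cite{BM}.
\end{examp}

When the curvature reduces the structure group to a conformal one, there is no
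exceptional set.

\begin{theorem}\label{thm2}
Let $\Delta,\Delta'$ be equiregular, and let $\Delta$ have finite type
everywhere. Suppose they carry metrics for which every local diffeomorphism
taking $\Delta$ to $\Delta'$ is conformal. Then every quasiconformal
homeomorphism $f:M\to M'$ is a $C^\infty$ diffeomorphism.
\end{theorem}

\begin{proof}
Give $\g_{-k}$ the quotient metric of $\g_{-1}^{\otimes k}$, and use frames that
are orthonormal for these metrics. If $\|\cdot\|_0$ is the operator norm, then
$J\le\|A\|_0^Q$, with equality exactly when $A$ is conformal.

Run the preceding proof with $\|a\|^2=\|a\|_0^2+c|a|^2$. It gives points where
$f$ is smooth and $c|v|^2\le h\le\tau$, with $\tau$ arbitrarily small. At these
points $\|A\|^Q/J$ is arbitrarily close to $K$, and by the hypothesis it equals
$(1+mc)^{Q/2}$. So $K=(1+mc)^{Q/2}$. Letting $c\to0$, we see that
$J=\|A\|_0^Q$ and $A$ is conformal almost everywhere.

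Now let $x_0$ be any point. Take $t_l\to0$, and choose $\lambda_l$ so that $j$
has mean $1$ on $B$. A subsequence of the blow-ups $F_{x_0,t_l}$ converges
locally uniformly to a quasisymmetric map
$F_\infty:G_{x_0}\to G'_{f(x_0)}$. The measures $j\,d\xi$ converge weakly to
$J_\infty\,d\xi$. By (\ref{e1}), $A/\lambda_l\to A_\infty$ weakly in
$L^Q_{loc}$. Lower semicontinuity gives $\|A_\infty\|_0^Q\le J_\infty$, so
$A_\infty$ is conformal and $F_\infty$ is $1$-quasiconformal \cite{CCLO}. Such
maps of Carnot groups are smooth \cite{CC}, and smooth global quasiconformal
maps of Carnot groups of finite type are affine \cite{CO}. Hence
$F_\infty=\hat E$ with $E$ orthogonal.

Use this $E$, the norm $\|a\|=|a|/\sqrt m$, the corresponding form $\ell$, and
$K=1$. Condition (\ref{e5}) holds as before, and by the weak convergence
$D(x_0,t_l)\to0$. So Proposition \ref{prop4} applies with $p_*=x_0$.
\end{proof}

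\begin{examp}\label{ex2}\rm
Let the Cartan quartic of a $(2,3,5)$ distribution have no multiple real root at
any point. Its squared norm is then a proper function with positive Hessian on
the hyperbolic plane of unimodular metrics on $\Delta_x$. The minimum point
defines a smooth invariant conformal structure. Thus all quasiconformal
homeomorphisms between such manifolds are diffeomorphisms.
\end{examp}

Finally we show that the finite type assumption cannot be omitted.

\begin{theorem}\label{thm3}
For every $k\ge1$ there are two smooth equiregular bracket generating
distributions that are $C^k$-diffeomorphic, and so locally bi-Lipschitz
equivalent, but are not $C^\infty$-diffeomorphic on any non-empty open sets.
\end{theorem}

\begin{proof}
By \cite{JT} there is a smooth complex vector field $L$ on a ball
$\Sigma\subset\R^3$, with $L,\bar L,[L,\bar L]$ independent, such that all local
$C^2$ solutions of $LH=0$ are locally constant.

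We first find $u\in C^{k+1}(\Sigma)$ that is smooth on no open set, while $g=Lu$
is smooth. At any point $p$ the CR structure defined by $L$ is formally that of
a strictly pseudoconvex hypersurface. The Levi polynomial and Borel's lemma give
a smooth function $\psi$ near $p$ such that $\psi(p)=0$, $d_p\psi\ne0$,
$\op{Re}\psi\ge c|x-p|^2$, and $L\psi$ is flat at $p$. A cut-off of
$\psi^{k+3/2}$ is not smooth at $p$, and it lies in the Fr\'echet space
$\{u\in C^{k+1}:Lu\in C^\infty\}$. By the open mapping theorem, the elements of
this space that are smooth on a given ball form a meager set. Baire's theorem
now provides $u$.

Let $M_g\subset J^1(\Sigma,\C\times\R^2)$ be the equation $Lz=g$ on functions
$(z,y_1,y_2)$, equipped with the Cartan distribution $\Delta$. This distribution
is equiregular of depth two. Adding $j^1u$ to the jet of $z$ is a $C^k$
equivalence $M_0\to M_g$.

Let $\zeta_1,\zeta_2,\zeta_3$ be the coframe dual to $L,\bar L,[L,\bar L]$. The
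complex annihilator of $\Delta$ is spanned by
$\sigma=dz-g\zeta_1-z_2\zeta_2-z_3\zeta_3$, by $\bar\sigma$, and by the contact
forms of $y_1,y_2$. Let $V\subset\Delta\otimes\C$ be the bundle tangent to the
fibers over $J^0$. It is spanned by vectors whose adjoint action in the symbol
has rank one. Because of $y_1,y_2$, the rank is at least two for all vectors
outside $V$. So $V$ is intrinsically defined. For $\chi$ in the annihilator, the
map $V\to((\Delta\otimes\C)/V)^*$, $Y\mapsto\iota_Yd\chi$, is onto unless $\chi$
is proportional to $\sigma$ or to $\bar\sigma$. Therefore the bundle
 $$
\C\sigma+\iota_Vd\sigma=\langle dz-g\zeta_1,\ \zeta_2,\ \zeta_3\rangle
 $$
is intrinsically defined up to conjugation. On $M_0$ it contains $dz$.

Suppose there is a smooth local equivalence from $M_g$ to $M_0$. It pulls back
$z$ or $\bar z$ to a smooth function $Z$ whose differential is a non-zero
section of this bundle. So $Z=Z(x,z)$ is holomorphic in $z$, and
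$LZ+g\,\partial_zZ=0$. The function $H(x,a)=Z(x,u(x)+a)$ satisfies $LH=0$, so it
does not depend on $x$. Thus $Z=H(z-u(x))$, where $H$ is holomorphic and
$H'\ne0$. Then $u=z-H^{-1}(Z)$ is smooth on an open set, a contradiction.
\end{proof}

\begin{rk}
The distributions of Theorem \ref{thm3} are not analytic. We do not know whether
analytic distributions of infinite type can be quasiconformally equivalent and
yet nowhere diffeomorphic.
\end{rk}

\end{document}
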